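\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}
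\DeclareMathOperator{\Pic}{Pic}

\title{The Affine Closure of $T^*(G/U_P)$\\ and of Coisotropic Hamiltonian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-4em}

\begin{abstract}
Let $M$ be a smooth coisotropic Hamiltonian variety for a reductive group. We prove that $\C[M]$ is finitely generated and that its spectrum has symplectic singularities. This applies to the cotangent bundle of every smooth spherical variety, in particular to $T^*(G/U_P)$ for all $G$ and $P$, and to the Moore--Tachikawa varieties in every Lie type. For an arbitrary Hamiltonian variety we give a necessary and sufficient condition in terms of its invariants. We also exhibit a homogeneous space of complexity one for which the conclusion fails.
\end{abstract}

\section{Introduction}

Let $G$ be a connected reductive group over $\C$, and let $U_P$ be the unipotent radical of a parabolic subgroup $P$. The affine closure of a variety $M$ is the scheme
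$$\overline{M}=\Spec\C[M].$$
Suppose first that $P$ is a Borel subgroup, and write $U=U_P$. Then $\C[T^*(G/U)]$ is finitely generated \cite{GR}, and Ginzburg and Kazhdan \cite{GK} conjectured that its spectrum has symplectic singularities in the sense of Beauville \cite{B}. Jia \cite{J} proved this for $G=\SL_n$, and Gannon \cite{Ga} proved it for all $G$. For other parabolic subgroups even finite generation is a problem. The study of partial implosions \cite{DHK,BDGHZ} led to the following expectation; see \cite[\S1.4]{FL}.

\begin{Conjecture}\label{conj}
For all $G$ and $P$, the algebra $\C[T^*(G/U_P)]$ is finitely generated, and $\overline{T^*(G/U_P)}$ has symplectic singularities.
\end{Conjecture}

Gannon and Webster \cite{GW} proved this for $\SL_n$ and $\mathrm{GL}_n$ using Coulomb branches. The corresponding statement for $T^*X$ is also known when $X$ is a quasi-affine horospherical homogeneous space, by Fu and Liu \cite{FL}, and when $X$ is a smooth projective equivariant compactification of a reductive group, by Kononenko \cite{Ko}.

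All these cotangent bundles are \emph{coisotropic}, or multiplicity-free, for a suitable group: every invariant rational function is algebraic over the functions pulled back by the moment map from $\g^*\git G$. We show that no other hypothesis is needed.

\begin{Theorem}\label{main}
Let $M$ be a smooth coisotropic Hamiltonian $G$-variety. Then $\C[M]$ is finitely generated, the map $M\to\overline M$ is birational, and $\overline M$ has symplectic singularities.
\end{Theorem}

In section \ref{criterion}, we reduce such statements to a bound on the poles of the Liouville volume form. In section \ref{hamiltonian}, we characterize the Hamiltonian varieties that satisfy the conclusion of Theorem \ref{main}, and we deduce that theorem. In section \ref{applications}, we apply it to $T^*X$ for every smooth spherical variety $X$, and show that the singularities are terminal when $X$ is quasi-affine. This proves Conjecture \ref{conj}. We also show there that the Moore--Tachikawa varieties are of finite type, which was known in type $A$ \cite{BFN}. In section \ref{example}, we show that ``spherical'' cannot be weakened to ``complexity at most one'', even for quasi-affine homogeneous spaces.

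Fu and Liu \cite{FL} applied the minimal model program and Namikawa's extension theorem to this problem. The idea of finding $\overline M$ inside a relative log canonical model appears in \cite{Ko}, as does a computation of the Liouville form of $T^*G$ over a discrete valuation ring. That paper builds its model from a logarithmic cotangent bundle, whereas we need no explicit compactification. Lemma \ref{normal} is a version along arcs of the local structure method of Guillemin--Sternberg and Knop; compare \cite{Kn1,Lo}.

\section{A Criterion for Symplectic Singularities}\label{criterion}

Varieties are irreducible and defined over $\C$. A normal variety $Y$ has \emph{symplectic singularities} if $Y_\sm$ carries a symplectic form that extends regularly to every resolution of $Y$. Throughout, $(M,\omega)$ is a smooth symplectic variety of dimension $2n$.

\begin{Definition}
We say that $M$ \emph{has a symplectic affine closure} if $\C[M]$ is finitely generated, $M\to\overline M$ is birational, and $\overline M$ has symplectic singularities with respect to $\omega$.
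\end{Definition}

We test differential forms along arcs. Let $k$ be an algebraically closed field with a finite transcendence basis $y_1,\dots,y_s$ over $\C$, and put
$$\cO=k[[t]],\qquad \cK=k((t)).$$
The derivations $\partial_t$ and $\partial_{y_j}$, the latter acting on coefficients, make the exterior algebra over $\cK$ on $dt,dy_1,\dots,dy_s$ into a de Rham complex. A $\cK$-point $p$ of a smooth variety pulls a form $\alpha$ back to an element $p^*\alpha$ of this complex. We call an element \emph{regular} if its coefficients lie in $\cO$. Replacing $t$ by a root of $t$ does not affect regularity, and we do so freely.

An \emph{arc} of a finitely generated field $F/\C$ is a $\C$-embedding of $F$ into such a field $\cK$. By Puiseux's theorem, an arc extends to any finite extension of $F$.

\begin{Definition}
Let $A\subset F$ be a finitely generated subalgebra. A form $\alpha\in\Omega^j_{F/\C}$ is \emph{regular over $A$} if it is regular along every arc that maps $A$ into $\cO$. This property does not change under finite extensions of $F$.
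\end{Definition}

\begin{Lemma}\label{arcs}
Let $V$ be a smooth variety with function field $F$ that is proper over $\Spec A$. Then $\alpha$ is regular over $A$ if and only if it is a regular form on $V$.
\end{Lemma}
\begin{proof}
An arc that maps $A$ into $\cO$ gives an $\cO$-point of $V$, by properness. This proves the ``if'' part. Conversely, let $t,y_1,\dots,y_s$ be local coordinates at the generic point of a prime divisor $\{t=0\}$ of $V$. Completing the local ring gives an arc that maps $A$ into $\cO$. Regularity along this arc means that $\alpha$ has no pole on the divisor.
\end{proof}

Lifting to a resolution that is an isomorphism over $Y_\sm$ gives, in the same way, the following fact for a variety $Y$ with symplectic singularities:
\begin{equation}\label{lift}
p\in Y(\cO)\cap Y_\sm(\cK)\quad\Longrightarrow\quad p^*\omega\text{ is regular.}
\end{equation}

\begin{Proposition}\label{crit}
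The variety $M$ has a symplectic affine closure if and only if $\omega^n$ is regular over some finitely generated subalgebra $A\subset\C[M]$ with fraction field $\C(M)$.
\end{Proposition}
\begin{proof}
For the ``only if'' part, take $A=\C[M]$.

Conversely, suppose that $A$ is given. By Chow's lemma, $M$ has a quasi-projective open subset whose complement has codimension at least $2$. This subset has the same regular functions, so we may assume that $M$ is quasi-projective. Choose a smooth variety $V\supset M$, projective and birational over $\Spec A$, such that $\Delta=V\setminus M$ is a simple normal crossing divisor.

By Lemma \ref{arcs}, the canonical divisor $K_V=\mathrm{div}(\omega^n)$ is effective. It is supported on $\Delta$. Hence
$$D=K_V+\tfrac12\Delta$$
is effective, and its support is exactly $\Delta$. The pair $(V,\frac12\Delta)$ is klt, and $D$ is big over $\Spec A$ because $V\to\Spec A$ is birational.

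By \cite[Theorem 1.2]{BCHM}, such a pair has a log canonical model over $\Spec A$. This is a birational map $\phi:V\dashrightarrow V'$ to a normal variety, projective over $\Spec A$, with the following properties. The map $\phi^{-1}$ contracts no divisor, the pair $(V',\frac12\phi_*\Delta)$ is klt, the divisor $\phi_*D$ is ample, and $H^0(V,jD)=H^0(V',j\phi_*D)$ for all sufficiently divisible $j$. So the complement $Y\subset V'$ of the support of $\phi_*D$ is affine and klt, and
$$\C[Y]=\bigcup_jH^0(V',j\phi_*D)=\bigcup_jH^0(V,jD)=\C[M].$$
Thus $\C[M]$ is finitely generated, and $M\to\overline M=Y$ is birational.

Every prime divisor of $Y$ is the transform of a prime divisor of $M$. Therefore $\omega$ is regular and nondegenerate in codimension one on $Y$, and hence on all of $Y_\sm$. In particular $K_Y=0$, so $Y$ has rational Gorenstein singularities. By \cite[Theorem 6]{N1}, a rational Gorenstein variety with a symplectic form on its smooth locus has symplectic singularities.
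\end{proof}

\section{The Affine Closure of a Coisotropic Variety Has Symplectic Singularities}\label{hamiltonian}

Identify $\g^*$ with $\g$ by a nondegenerate invariant symmetric form $\langle\ ,\ \rangle$, and fix a Cartan subalgebra $\mathfrak t$. Let $G$ act on $(M,\omega)$ with equivariant moment map $\mu:M\to\g$. We use the moment map condition in the form
\begin{equation}\label{action}
(gp)^*\omega=p^*\omega+d\langle\mu(p),g^{-1}dg\rangle,
\end{equation}
which computes the pull-back of $\omega$ under the action map $G\times M\to M$.

Let $r$ be the dimension of the image of $M$ in $\g\git G$. Let $\delta$ be the dimension of the adjoint orbit of $\mu(p)$ for general $p\in M$. Each fiber of $\g\to\g\git G$ is a finite union of orbits, so $\mu(M)$ has dimension $\delta+r$. The rank of $d_p\mu$ equals $\dim Gp$ at every point $p$. Hence general orbits in $M$ have dimension $\delta+r$, and
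$$\mathrm{trdeg}\,\C(M)^G=2c+r,\qquad\text{where } c=n-r-\delta/2.$$
Thus $c\geq0$, and $M$ is coisotropic exactly when $c=0$.

Let $m\in M(\C(M))$ be the generic point. Let $E$ be the algebraic closure of $\C(M)^G$ inside an algebraic closure of $\C(M)$. By Rosenlicht's theorem, $m=gm_0$ for some $m_0\in M(E)$ and some point $g$ of $G$ over a finite extension of $\C(M)$. After moving $m_0$ by $G(E)$, the Jordan decomposition of $\mu(m_0)$ takes the form
$$\mu(m_0)=\tau+e,\qquad \tau\in\mathfrak t(E),\quad e\in\fl(\C).$$
Here $L\subset G$ is the Levi subgroup that centralizes $\tau$. We can take $e$ to be constant because $\fl$ has finitely many nilpotent orbits. We call such an $m_0$ a \emph{base point}. Fix one, together with a finite extension $E_0\subset E$ of $\C(M)^G$ over which it is defined.

Choose a basis $\chi_i$ of the character group of $L$. Since $\tau$ is central in $\fl$, we can write $\langle\tau,\cdot\,\rangle=\sum_i\tau_i\,d\chi_i$ on $\fl$. The elements $\tau_i\in E_0$ are integral over $\mu^*\C[\g]^G$, and they generate a field of transcendence degree $r$. For each set $I=\{i_1<\dots<i_r\}$ of indices, define
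$$\Omega_I=(m_0^*\omega)^c\wedge d\tau_{i_1}\wedge\dots\wedge d\tau_{i_r}\ \in\ \Omega^{2c+r}_{E_0/\C}.$$
One may think of $\Omega_I$ as the Liouville volume of a general Hamiltonian reduction of $M$, multiplied by a volume form in the eigenvalues of the moment map.

\begin{Lemma}\label{normal}
Fix an arc of $E_0$, and regard $m_0$ as a point of $M(\cK)$. Let $p=gm_0$ with $g\in G(\cK)$, and suppose that $\mu(p)\in\g(\cO)$. Then all $\tau_i$ lie in $\cO$, and
$$p^*\omega=m_0^*\omega+\beta+\sigma,\qquad \beta=\sum_i d\tau_i\wedge\frac{df_i}{f_i},$$
where $f_i\in\cK^\times$ and $\sigma$ is regular. Moreover, there is a subfield $F_1\subset\cK$ of transcendence degree at most $\delta$ over $\C$ such that $\sigma$ comes from $\Omega^2_{F_1/\C}$ and $\mu(p)\in\g(E_0F_1)$.
\end{Lemma}
\begin{proof}
The elements $\tau$ and $\mu(p)$ have the same image in $\g\git G$, so $\tau_i\in\cO$.

Choose opposite parabolic subgroups $Q=LN$ and $LN^-$, with unipotent radicals $N$ and $N^-$. Since $G/Q$ is proper, $gQ$ extends to an $\cO$-point of $G/Q$. This point lies in a translate of the big cell by some $w\in G(\C)$. So we can write
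$$g=w\,v\,u\,l,\qquad v\in N^-(\cO),\quad u\in N(\cK),\quad l\in L(\cK).$$
Put $e'=\Ad(l)e$. Then $\mu(ulm_0)=\tau+e'+\nu$ for some $\nu\in\fn(\cK)$. This element equals $\Ad(wv)^{-1}\mu(p)$, which lies in $\g(\cO)$. Hence $e'\in\fl(\cO)$ and $\nu\in\fn(\cO)$.

Now apply \eqref{action} to $l$, $u$, $v$ and $w$ in turn. Since $\fl$ is orthogonal to $\fn$ and to $\fn^-$, we obtain
$$p^*\omega=m_0^*\omega+d\langle\tau,l^{-1}dl\rangle+d\langle e,l^{-1}dl\rangle+d\langle\nu,v^{-1}dv\rangle.$$
The second term on the right is $\beta$, with $f_i=\chi_i(l)$. Let $\sigma$ be the sum of the last two terms. The last one is regular because $\nu$ and $v$ are $\cO$-points. The other is the pull-back by $e'$ of the Kirillov--Kostant form of the nilpotent orbit $\Ad(L)e$. The normalized closure of this orbit has symplectic singularities \cite{Pa}, and $e'$ gives an $\cO$-point of it. So $\sigma$ is regular by \eqref{lift}.

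Finally, let $F_1$ be generated by the coordinates of the point $(e',\nu,v)$. This is a point of $\Ad(L)e\times\fn\times N^-$, a variety of dimension $\delta$. The form $\sigma$ is pulled back from that variety, and $\mu(p)=\Ad(wv)(\tau+e'+\nu)$.
\end{proof}

\begin{Lemma}\label{affine}
Let $A\subset\C[M]^G$ be a finitely generated subalgebra of transcendence degree $2c+r$. Let $B$ be the algebra generated by $A$ and the components of $\mu$. Then $M_b=\{b\neq0\}$ is affine for some nonzero $b\in B$.
\end{Lemma}
\begin{proof}
A general orbit in $M$ is dense in a component of a fiber of $M\to\Spec A$, and $\mu$ maps it onto an orbit of dimension $\delta$. So $B$ has transcendence degree $2c+r+\delta=2n-r$. The geometric generic fiber $\Phi$ of $M\to\Spec B$ is therefore smooth of pure dimension $r$. We work over its algebraically closed ground field.

The map $\mu$ takes a single value $\xi$ on $\Phi$. Let $C$ be the connected center of $G_\xi^\circ$; it acts on $\Phi$. For $f\in\C[\g]^G$, the gradient of $f$ at $\xi$ lies in the center of $\g_\xi$, which is the Lie algebra of $C$. Hence the Hamiltonian vector of $f\circ\mu$ at a point $p\in\Phi$ is tangent to $Cp$. These vectors span a space of dimension $r$ at every $p\in\Phi$, by generic smoothness of the map from $M$ to the closure of its image in $\g\git G$.

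So every $C$-orbit is open in $\Phi$. Since $C$ is commutative, its orbits are affine. Thus $\Phi$ is a finite disjoint union of affine varieties. Affineness descends to the generic fiber, and then spreads out over a principal open subset of $\Spec B$.
\end{proof}

\begin{Theorem}\label{general}
Let $M$ be a smooth Hamiltonian $G$-variety, with any choice of base point. The following are equivalent.
\begin{enumerate}
\item[(1)] $M$ has a symplectic affine closure.
\item[(2)] There is a finitely generated subalgebra $A\subset\C[M]^G$ of transcendence degree $2c+r$ over which all the forms $\Omega_I$ are regular.
\end{enumerate}
\end{Theorem}
\begin{proof}
$(2)\Rightarrow(1)$. Take $B$ and $b$ as in Lemma \ref{affine}. The algebra $\C[M_b]=\C[M][b^{-1}]$ is finitely generated. So there is a finitely generated algebra $A'$ with
$$B\subset A'\subset\C[M],\qquad A'[b^{-1}]=\C[M_b].$$
By Proposition \ref{crit}, it suffices to show that $\omega^n$ is regular along every arc of $\C(M)$ that maps $A'$ into $\cO$. If $b$ maps to a unit, the arc is an $\cO$-point of $M_b$, and we are done. So assume that $b=t^sb_0$ with $s>0$ and $b_0\in\cO^\times$.

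Extend the arc to a finite extension of $\C(M)$ that contains $E_0$ and over which $m=gm_0$. Lemma \ref{normal} gives $m^*\omega=m_0^*\omega+\beta+\sigma$. Consider a term $(m_0^*\omega)^a\wedge\beta^j\wedge\sigma^h$ of the $n$-th power, so that $a+j+h=c+r+\delta/2$. By the transcendence degrees of $F_1$, $\C(\tau)$ and $E_0$, this term vanishes unless
$$h\leq\delta/2,\qquad j\leq r,\qquad 2a+j\leq 2c+r.$$
The first and third inequalities give $2c+2r\leq 2a+2j\leq 2c+r+j$. Hence $j=r$, $a=c$ and $h=\delta/2$. So $m^*\omega^n$ is a linear combination, with constant coefficients, of the forms
\begin{equation}\label{terms}
\Psi_I\wedge\bigwedge_{i\in I}\frac{df_i}{f_i},\qquad\text{where }\Psi_I=\Omega_I\wedge\sigma^{\delta/2}.
\end{equation}

The form $\Psi_I$ is regular, by (2) and Lemma \ref{normal}. It has degree $2c+r+\delta$, and it comes from the field $E_0F_1$, whose transcendence degree is at most $2c+r+\delta$. This field contains $b$. Therefore $\Psi_I\wedge db=0$, that is,
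$$\Psi_I\wedge\frac{dt}{t}=-\frac1s\,\Psi_I\wedge\frac{db_0}{b_0}.$$
So $\Psi_I\wedge dt/t$ is regular too. Each $df_i/f_i$ is the sum of a regular form and an integer multiple of $dt/t$. It follows that all the forms \eqref{terms} are regular.

$(1)\Rightarrow(2)$. The action and the moment map pass to $Y=\overline M$. Take $A=\C[Y]^G$. By \cite{Ka}, $Y$ has a finite stratification by smooth symplectic Poisson subvarieties. So it is strongly equidefectinal in the sense of \cite[Definition 1.2.8 and Proposition 3.1.7]{Lo}. For a normal affine Hamiltonian variety with this property, \cite[Theorem 1.2.9]{Lo} states that $\C(Y)^G$ is the fraction field of $\C[Y]^G$. Thus $A$ has transcendence degree $2c+r$.

Consider an arc of $E_0$ that maps $A$ into $\cO$. We use the usual semistable reduction argument. The quotient of $Y\times_{\Spec A}\Spec\cO$ by $G$ is $\Spec\cO$, so the closure of the orbit of $m_0$ in this scheme surjects onto $\Spec\cO$. Take a curve in this closure that meets both the special fiber and the orbit, and normalize it. After replacing $t$ by a root, we obtain $g\in G(\cK)$ such that $p=gm_0$ maps to an $\cO$-point of $Y$.

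The point $p$ lies in every dense $G$-stable open subset of $M$, so it maps to $Y_\sm(\cK)$. By \eqref{lift}, $p^*\omega$ is regular. Also $\mu(p)\in\g(\cO)$, so $m_0^*\omega+\beta$ is regular by Lemma \ref{normal}. Any product of $r+1$ of the forms $d\tau_i$ vanishes. Hence
$$\Omega_I=(m_0^*\omega+\beta)^c\wedge d\tau_{i_1}\wedge\dots\wedge d\tau_{i_r},$$
and this is regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Here $c=0$. The algebra $A=\mu^*\C[\g]^G$ has transcendence degree $r$. The $\tau_i$ are integral over $A$, so the forms $\Omega_I=d\tau_{i_1}\wedge\dots\wedge d\tau_{i_r}$ are regular over $A$. Now apply Theorem \ref{general}.
\end{proof}

\section{Cotangent Bundles and Moore--Tachikawa Varieties}\label{applications}

The proofs in \cite{J,Ga} first show that the singular locus has codimension at least $4$. For us this bound is a consequence. The last step of the proof adapts an argument of Matsushita \cite{Ma} for Lagrangian fibrations.

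\begin{Proposition}\label{terminal}
Let $X$ be a smooth quasi-affine variety such that $T^*X$ has a symplectic affine closure $Y$. Then the singular locus of $Y$ has codimension at least $4$, and $Y$ has terminal singularities.
\end{Proposition}
\begin{proof}
The second statement follows from the first by \cite[Corollary 1]{N2}. The components of the singular locus have even codimension \cite{Ka}. Suppose that one of them, $S$, has codimension $2$.

The algebra $\C[X]$ is the degree zero part of $\C[T^*X]$, so it is finitely generated. Since $X$ and $T^*X$ are quasi-affine, they are open in $\overline X$ and $Y$, with complements of codimension at least $2$ \cite[Theorem 4.2]{Gr}. If $f\in\C[X]$ and $X_f$ is affine, then $Y_f=T^*X_f$. So the preimage of $X$ under $Y\to\overline X$ is $T^*X$, and $S$ maps into $\overline X\setminus X$.

Choose $f_1,f_2\in\C[X]$ that vanish on $\overline X\setminus X$ and whose common zero set in $\overline X$ has codimension $2$. Their common zero set in $Y$ also has codimension $2$, so $S$ is one of its components. Functions pulled back from $X$ Poisson commute, and therefore
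\begin{equation}\label{commute}
df_1\wedge df_2\wedge\omega^{n-1}=0.
\end{equation}

Near a general point of $S$, the variety $Y$ is analytically isomorphic to $(\C^2/\Gamma)\times\C^{2n-2}$ for a nontrivial finite subgroup $\Gamma\subset\SL_2$ \cite{Re}. Pull everything back to a small ball in $\C^{2n}$. The quotient map is \'etale in codimension one, so $\omega$ becomes a $\Gamma$-invariant symplectic form. The set $\widetilde S=\{f_1=f_2=0\}$ is the fixed locus of $\Gamma$, and hence a symplectic submanifold.

Let $a$ be a regular value of $f_2/f_1$ on $\{f_1\neq0\}$, and let $W=\{f_2=af_1\}$. By \eqref{commute}, the form $df_1\wedge\omega^{n-1}$ restricts to zero on $W\setminus\widetilde S$. On the normalization of $W$, the zero divisor of $f_1$ is finite and surjective over $\widetilde S$. At a general point of this divisor we have $f_1=s^j$ for a local coordinate $s$. Then $ds\wedge\omega^{n-1}=0$, so $\omega^{n-1}$ restricts to zero on $\{s=0\}$, and hence on $\widetilde S$. This contradicts the fact that $\widetilde S$ is symplectic of dimension $2n-2$.
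\end{proof}

The \emph{complexity} of a $G$-variety is the codimension of a general orbit of a Borel subgroup. A normal $G$-variety of complexity zero is called \emph{spherical}.

\begin{Theorem}\label{spherical}
For every smooth spherical variety $X$, the cotangent bundle $T^*X$ has a symplectic affine closure. If $X$ is quasi-affine, then $\overline{T^*X}$ is terminal, and its singular locus has codimension at least $4$.
\end{Theorem}
\begin{proof}
For $M=T^*X$, the number $c$ is the complexity of $X$ \cite[Satz 7.1]{Kn1}. So $T^*X$ is coisotropic, and we apply Theorem \ref{main} and Proposition \ref{terminal}.
\end{proof}

\begin{Corollary}\label{parabolic}
Conjecture \ref{conj} holds. Moreover, $\overline{T^*(G/U_P)}$ is terminal and $\mathbb Q$-factorial. It has a symplectic resolution if and only if $\overline{G/U_P}$ is smooth.
\end{Corollary}
\begin{proof}
Let $L_P$ be a Levi factor of $P$. The variety $X=G/U_P$ is quasi-affine, and it is spherical for $G\times L_P$ by the Bruhat decomposition. So Theorem \ref{spherical} applies. The class group of $Y=\overline{T^*X}$ is $\Pic(T^*X)=\Pic(X)$, which embeds into the finite group $\Pic(G)$. Hence $Y$ is $\mathbb Q$-factorial.

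A crepant resolution of a terminal $\mathbb Q$-factorial variety is an isomorphism. So $Y$ has a symplectic resolution if and only if it is smooth. If $Y$ is smooth, then so is $\overline X$, since it is the fixed locus of the scaling action of $\C^*$. If $\overline X$ is smooth, then $Y=T^*\overline X$.
\end{proof}

\begin{Remark}
Fu and Liu conjectured that a certain projective bundle over the flag variety, built from $\fu_P^\perp$, is of Fano type \cite[Conjecture 1.7]{FL}. They showed that this is equivalent to Conjecture \ref{conj} for semisimple $G$ \cite[Theorem 1.6]{FL}. So their conjecture holds as well.
\end{Remark}

Theorem \ref{general} also gives examples of arbitrary complexity. In the next statement, $Z$ may be any smooth affine $L_P$-variety.

\begin{Corollary}
Let $Z$ be a smooth $L_P$-variety, on which $P$ acts through $L_P$. If $T^*Z$ has a symplectic affine closure, then so does $T^*(G\times_PZ)$.
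\end{Corollary}
\begin{proof}
Let $\mu_Z$ and $\omega_Z$ be the moment map and the symplectic form of $T^*Z$. We have
$$M=T^*(G\times_PZ)=G\times_P\{(z,\xi)\in T^*Z\times\mathfrak p\mid \xi-\mu_Z(z)\in\fu_P\}.$$
In particular $\C[T^*Z]^{L_P}\subset\C[M]^G$. Let $z_0$ be a base point of $T^*Z$ with $\mu_Z(z_0)=\tau+e$, and let $c,r,\delta_Z$ be the numbers attached to $T^*Z$. Let $L$ be the centralizer of $\tau$ in $G$.

Induction of nilpotent orbits preserves codimension \cite{LS}. So there is a constant $\nu\in\fu_P\cap\fl$ such that the centralizer of $e+\nu$ in $L$ has the same dimension as the centralizer of $e$ in $L\cap L_P$. The $G$-orbit of $\tau+e+\nu$ then has dimension $\delta=\delta_Z+2\dim U_P$.

Put $m_0=[1,z_0,\tau+e+\nu]$, and let $M'\subset M$ be the smallest closed $G$-stable subvariety through which $m_0$ factors. Then $\dim\mu(M')=\delta+r$, so general orbits in $M'$ have dimension at least $\delta+r$. The algebra $\C[T^*Z]^{L_P}$ embeds into $\C[M']^G$, and it has transcendence degree $2c+r$ by Theorem \ref{general}. Hence $\dim M'\geq\delta+2r+2c=\dim M$.

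So $m_0$ is a base point of $M$, with the same $c$, $r$ and $\tau$. Since $m_0^*\omega=z_0^*\omega_Z$, condition (2) of Theorem \ref{general} passes from $T^*Z$ to $M$.
\end{proof}

Now let $G$ be semisimple. Let $\mathcal S\subset\g$ be a Kostant slice, and let $J\to\mathcal S$ be the group scheme of centralizers. For $k\geq1$, let $J_k$ be the kernel of the multiplication map from the $k$-fold fiber power of $J$ to $J$. The \emph{open Moore--Tachikawa variety} of Ginzburg and Kazhdan is
$$M_k=(G^k\times\mathcal S)/J_k.$$
It is a smooth Hamiltonian $G^k$-variety with moment map $[g_1,\dots,g_k,s]\mapsto(\Ad(g_i)s)_i$; see \cite{Bi,CM1}. This map makes $M_k$ a $J$-torsor over the $k$-fold fiber power of $\g_{\mathrm{reg}}$ over $\mathcal S$.

\begin{Corollary}
For every semisimple group $G$ and every $k\geq1$, the Moore--Tachikawa variety $\overline{M_k}$ is of finite type and has symplectic singularities.
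\end{Corollary}
\begin{proof}
The $G^k$-orbits are the fibers of $M_k\to\mathcal S\cong\g\git G$, so $M_k$ is coisotropic.
\end{proof}

As explained in \cite[\S1.1]{CM2}, this finiteness is the statement to which Ginzburg and Kazhdan reduced the Moore--Tachikawa conjecture.

\section{A Counterexample in Complexity One}\label{example}

One might hope that Theorem \ref{spherical} holds for every quasi-affine homogeneous space with finitely generated coordinate ring. It does not. Fix distinct numbers $z_1,\dots,z_4\in\C$. Identify the upper unitriangular subgroup $U$ of $\SL_2^4$ with $\C^4$, and put
$$H=\Big\{u\in\C^4\ \Big|\ \sum u_i=\sum z_iu_i=0\Big\}\cong\mathbb G_a^2,\qquad X=\SL_2^4/H.$$
The diagonal torus $\C^*$ of the diagonal copy of $\SL_2$ normalizes $H$, so $\SL_2^4\times\C^*$ acts on $X$.

We will show that $R=\C[\fh^\perp]^H$ is not finitely generated. Linear actions of $\mathbb G_a^2$ with this property were found recently in \cite{H14}, and we claim no priority for that phenomenon. What we need is an action on a space of the form $\fh^\perp$. The example is modeled on Okamoto's space of initial conditions for the sixth Painlev\'e equation, which has only constant regular functions.

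The space $\fh^\perp$ consists of the quadruples of matrices $\left(\begin{smallmatrix}a_i&b_i\\c_i&-a_i\end{smallmatrix}\right)$ with $c_i=y-z_ix$ for some $x,y\in\C$. The group $H$ fixes $x$ and $y$, and acts by
$$a_i\mapsto a_i+u_ic_i,\qquad b_i\mapsto b_i-2u_ia_i-u_i^2c_i.$$
The torus $\C^*$ gives a grading $R=\bigoplus_wR_w$, in which $x$ and $y$ have degree $1$, the $a_i$ have degree $0$, and the $b_i$ have degree $-1$. Define
$$q_i=a_i^2+b_ic_i,\qquad\theta=\sum a_i,\qquad\Lambda=\C[\theta,q_1,\dots,q_4]\subset R_0.$$

\begin{Lemma}\label{graded}
We have $R_0=\Lambda$, and the $\Lambda$-module $R_1$ has infinite rank.
\end{Lemma}
\begin{proof}
Put $z=y/x$, $s_i=z-z_i$, $\Pi=\prod s_i$ and $\eta=\sum a_i/s_i$. On the open set where $x\prod c_i\neq0$, use the coordinates $x$, $z$, $q_i$ and $a_i/s_i$. The group $H$ translates $a_i/s_i$ by $xu_i$ and fixes the other coordinates. So the invariants of degree $w$ on this open set are the functions
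$$x^wQ,\qquad Q\in\Lambda[z,\Pi^{-1}][\eta].$$
We determine when such a function is regular along the five remaining divisors.

For the divisor $c_i=0$, put $\rho_i=\sum_{j\neq i}a_j/s_j$ and
$$\alpha_i=s_i\eta=a_i+s_i\rho_i,\qquad \gamma_i=s_i\eta^2-q_i/s_i=2a_i\rho_i+s_i\rho_i^2-xb_i.$$
These functions have no pole along the divisor. On it, we have $q_i=\alpha_i^2$, while $\alpha_i$, $\gamma_i$, $\theta$ and the $q_j$ with $j\neq i$ are algebraically independent. So the monomials $\alpha_i^\epsilon\gamma_i^h$, with $\epsilon\in\{0,1\}$ and $h\geq0$, remain linearly independent over $\Lambda$ there. As a polynomial in $\eta$, such a monomial has degree $2h+\epsilon$ and leading coefficient $s_i^{h+\epsilon}$. Hence $Q$ has a unique expansion in these monomials. The function $x^wQ$ is regular along $c_i=0$ if and only if no coefficient of this expansion has a pole at $z=z_i$.

For the divisor $x=0$, put
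$$\zeta=z^2\eta-z\theta=\sum z_ia_i\,z/s_i.$$
It restricts to $\sum z_ia_i$, which is transcendental over $\Lambda$ on the divisor. Since $x^w=y^wz^{-w}$, the function $x^wQ$ is regular along $x=0$ if and only if the coefficients of $Q$ in the basis $z^w\zeta^j$ have no pole at $z=\infty$.

Let $K$ be the fraction field of $\Lambda$. These local bases, together with the powers of $\eta$ at all other points, define vector bundles $\cE_{w,j}$ on $\mathbb P^1_K$ whose sections are polynomials of degree at most $j$ in $\eta$. We have shown that
$$R_w\otimes_\Lambda K=\bigcup_jH^0(\cE_{w,j}).$$
Taking leading coefficients, we see that the line bundle $\cE_{w,j}/\cE_{w,j-1}$ has degree
$$w+2j-4\lceil j/2\rceil=\begin{cases}w&\text{if $j$ is even},\\ w-2&\text{if $j$ is odd}.\end{cases}$$
For $w=1$ these line bundles have no $H^1$. So $\dim H^0(\cE_{1,j})=2\lfloor j/2\rfloor+2$, and $R_1$ has infinite rank.

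Now suppose that $Q=Q_j\eta^j+Q_{j-1}\eta^{j-1}+\cdots$ lies in $R_0$, with $j>0$ and $Q_j\neq0$. By the degree formula, $j=2h$ is even and $Q_j=\kappa\Pi^h$ with $\kappa\in K^\times$. Since $\gamma_i^h$ is even in $\eta$, the expansion at $z_i$ shows that $Q_{j-1}$ vanishes there to order at least $h$. So $Q_{j-1}$ is a polynomial in $z$ divisible by $\Pi^h$, which has degree $4h$. On the other hand, the expansion at infinity gives
$$Q_{j-1}=-j\kappa\theta\,z^{4h-1}+O(z^{4h-2}).$$
This is a contradiction. Hence every element of $R_0$ has degree zero in $\eta$, and $R_0=\Lambda$.
\end{proof}

\begin{Theorem}
The homogeneous space $X=\SL_2^4/H$ is quasi-affine and has complexity one for $\SL_2^4\times\C^*$. The algebra $\C[X]$ is finitely generated, but $\C[T^*X]$ is not.
\end{Theorem}
\begin{proof}
The space $X$ is quasi-affine because $H$ is unipotent. The orbits of the lower triangular Borel subgroup in the big cell are parametrized by $U/H\cong\C^2$, on which $\C^*$ acts by nontrivial scalars. So the complexity is one. By \cite{Kn2}, a normal unirational variety of complexity at most one has a finitely generated algebra of regular functions. This applies to $X$.

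If $\C[T^*X]$ were finitely generated, then so would be its algebra of $\SL_2^4$-invariants, which is $R$. Then $R_1$ would be a finitely generated $R_0$-module, contrary to Lemma \ref{graded}.
\end{proof}

\end{document}
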